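\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\nc}{\newcommand}
\nc{\Spec}{\operatorname{Spec}}
\nc{\Der}{\operatorname{Der}}
\nc{\Ext}{\operatorname{Ext}}
\nc{\Ker}{\operatorname{Ker}}
\nc{\Coker}{\operatorname{Coker}}
\nc{\Sing}{\operatorname{Sing}}
\nc{\pr}{\operatorname{pr}}
\nc{\fa}{\mathfrak a}\nc{\fd}{\mathfrak d}\nc{\fg}{\mathfrak g}
\nc{\fh}{\mathfrak h}\nc{\fj}{\mathfrak j}\nc{\fm}{\mathfrak m}
\nc{\fp}{\mathfrak p}\nc{\fq}{\mathfrak q}
\nc{\CE}{\mathcal E}\nc{\CF}{\mathcal F}\nc{\CI}{\mathcal I}
\nc{\CO}{\mathcal O}\nc{\CT}{\mathcal T}\nc{\CX}{\mathcal X}\nc{\CY}{\mathcal Y}
\nc{\bA}{\mathbb A}\nc{\bL}{\mathbb L}\nc{\bP}{\mathbb P}
\nc{\bQ}{\mathbb Q}\nc{\bZ}{\mathbb Z}
\newenvironment{thm}[1]{\label{#1}{\bf Theorem.\ }\em}{}
\newenvironment{prop}[1]{\label{#1}{\bf Proposition.\ }\em}{}
\newenvironment{lem}[1]{\label{#1}{\bf Lemma.\ }\em}{}
\newenvironment{cor}[1]{\label{#1}{\bf Corollary.\ }\em}{}

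\begin{document}

\title{Smoothability of singularities is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
No algorithm decides whether a singularity over $\overline{\bQ}$ is
smoothable. The problem is undecidable already for Cohen--Macaulay curves,
for reduced surfaces and for normal threefolds; in each of these classes it
is decidable in lower dimension. In fact, every recursively enumerable set of
integers is the set of smoothable members of a flat family over the affine
line. The proof rests on a calculation in the tangent dg Lie algebra of a
linear section of a cone.
\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

\subsection{}
Let $k$ be an algebraically closed field of characteristic zero. Every scheme
over $k$ has a tangent dg Lie algebra, whose Maurer--Cartan elements describe
its formal deformations~\cite{hi}. One of the first things one would like to
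learn from such a description is whether a given singularity can be deformed
away. We show that this question has no algorithmic answer.

A complete noetherian local $k$-algebra $B_0$ is called {\em smoothable} if
$B_0=B/tB$, where $B$ is a complete noetherian local ring, flat over $k[[t]]$,
such that $B[t^{-1}]$ is regular. A {\em singularity} is a scheme $X$ of finite
type over $k$ with a closed point $x$. It is smoothable if
$\widehat\CO_{X,x}$ is. There are two quite different cases.

\subsubsection{The singularity is isolated}
Here the tangent cohomology spaces $T^1$ and $T^2$ have finite dimension.
If $X$ is equidimensional, it has a versal deformation of finite
type~\cite{el}, and smoothability is read off from its discriminant. This
leads to an algorithm, see Appendix~\ref{app}.

\subsubsection{The singularity is not isolated}
Here $T^1$ usually has infinite dimension, and smoothability is understood
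only for special classes of singularities. Still, each $T^i$ is a finitely
generated module which can be computed from the equations of $X$, so one
might hope for a general criterion. This hope fails as soon as the singular
locus is a curve.

\subsection{Main result}

\subsubsection{}
\begin{thm}{main}
Let $S\subseteq\bZ$ be a recursively enumerable set and let $d\geq0$. There
exist a flat morphism $\CY\to\bA^1$ of affine $k$-schemes of finite type and
a section $x$ of it with the following properties.

1. For every $a\in k$ the singularity $(\CY_a,x(a))$ is Cohen--Macaulay of
dimension $d+1$, and its singular locus has dimension one. It is the total
space of a one-parameter deformation of an isolated singularity which does
not depend on $a$.

2. If $a\in S$, then $\CY_a$ is a fibre of a flat affine family of finite
type over $\bA^1$ all of whose other fibres are smooth.

3. If $a\in k\setminus S$, then $(\CY_a,x(a))$ is not smoothable.
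\end{thm}

The smoothings in (2) are algebraic and global, whereas (3) excludes even
formal local ones. Thus the result is the same for the formal, analytic and
algebraic notions of smoothability, both for germs and for affine schemes.

\subsection{Applications}
Taking for $S$ the set of primes, we get a family whose smoothable members
are indexed by the primes. In particular, smoothability is not a
constructible condition. Now take a non-recursive $S$. A Cohen--Macaulay
scheme whose singular locus has codimension $d$ is reduced if $d\geq1$ and
normal if $d\geq2$, so we obtain the following.

\subsubsection{}
\begin{cor}{undecidable}
Let $k=\overline\bQ$. There is no algorithm which decides from the equations
of a singularity whether it is smoothable. This remains true within each of
the following classes of Cohen--Macaulay singularities: curves, reduced
surfaces, normal threefolds. It also remains true if the embedding dimension
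and the degrees of the equations are bounded by a suitable constant.
\end{cor}

These dimensions cannot be lowered. Zero-dimensional schemes, reduced curves
and normal surfaces have isolated Cohen--Macaulay singularities, and for those
the problem is decidable by Proposition~\ref{isolated}. We make no claim about
Gorenstein singularities or about positive characteristic.

\subsection{Smoothings and polynomial equations}
Theorem~\ref{main} is deduced from the following universality result.

\subsubsection{}
\begin{thm}{universal}
Let $F_0\neq0,F_1,\ldots,F_s\in\bZ[w_1,\ldots,w_m]$ have order at least two at
the origin, and let $d\geq0$. There exists an isolated Cohen--Macaulay
singularity $X_0$ of dimension $d$ with the following property. To each arc
$\gamma\in(y\,k[[y]])^m$ on which all $F_i$ vanish one can assign a
deformation $X_\gamma$ of $X_0$ over $k[[y]]$, so that the total space
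$X_\gamma$ is smoothable if and only if there are $w\in k[[y,t]]^m$ and
$N\geq1$ with
\begin{equation}
\label{criterion}
\begin{gathered}
w(y,0)=\gamma(y),\qquad F_0(w)\in t^N\,k[[y,t]]^\times,\\
F_i(w)\in t^{N+1}\,k[[y,t]]\quad(1\leq i\leq s).
\end{gathered}
\end{equation}
\end{thm}

\subsubsection{}
Here is the mechanism. Let $Y$ be a smooth projective variety whose versal
base is given by equations $F(w)=0$. A linear section $h_1=\ldots=h_c=0$ of
the cone over $Y$ is smoothed by moving it off the vertex. Let
$u_1,\ldots,u_c$ be the parameters of this motion. The section also has
deformations $\eta_1,\ldots,\eta_c$ of positive weight, each $\eta_j$ running
over the {\em obstruction} space of $Y$. We show that these parameters are
tied by the equation
$$F(w)=u_1\eta_1+\ldots+u_c\eta_c .$$
The singularity $X_0$ is a fibre at which $w=u=0$ and the $\eta_j$ are linearly
independent. Near this fibre $u$ is determined by the other parameters, so one
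cannot leave the vertex without moving $w$ in a prescribed way.

The exponent $N$ in~(\ref{criterion}) is not bounded. This makes room for
polynomials of arbitrary degree in $z=y/t$, and hence for Hilbert's tenth
problem.

\subsection{Structure of the sections}
Section~\ref{sect:cone} bounds the weights in the tangent cohomology of a cone.
In Section~\ref{sect:linear} these bounds are used to find the above equation.
Theorem~\ref{universal} is proven in Section~\ref{sect:arcs} and
Theorem~\ref{main} in Section~\ref{sect:examples}. Appendix~\ref{app} treats
isolated singularities.

\subsection{Notation}
The word {\em degree} refers to the cohomological grading, and {\em weight} to
the grading coming from a $\mathbb G_m$-action. For a flat family $\CX\to V$
with fibres of pure dimension $d$ we denote by $\Sing(\CX/V)$ the non-smooth
locus, defined by the $d$-th Fitting ideal of $\Omega_{\CX/V}$. If it is finite
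over $V$, the annihilator of its structure sheaf in $\CO_V$ is called the
{\em discriminant ideal}. The same terms are used for formal families.
``Versal'' means formally versal.

\subsection{Relation to other works}
The first non-smoothable singularity was found by Thom; see~\cite{gr} for the
history and~\cite{st} for curves. Deformations and smoothings of non-isolated
singularities are studied in~\cite{js,tz}. A survey of undecidable problems,
including geometric ones, is~\cite{po}.

Vakil~\cite{va} proved that versal bases, among them those of isolated
threefold singularities, can have arbitrary singularities. We use his theorem
on Hilbert schemes of curves as an input. Jelisiejew~\cite{je} proved such a
result up to retraction for Hilbert schemes of points, using a
$\mathbb G_m$-action; our Theorem~\ref{base} also gives a retraction. What we
need in addition is control of the discriminant. Discriminants and smoothing
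arcs of certain normal surface singularities are described in~\cite{sc}. All
these results concern deformation spaces of finite dimension.

Several ideas in the proof are borrowed. The calculation of tangent cohomology
of cones goes back to Schlessinger~\cite{sch}, and the smoothing of a section
of a cone, together with the use of weights, to Pinkham~\cite{pi}. The relation
between $T^2$ of a singularity and $T^1$ of its hypersurface section is
exploited in~\cite{bc}. Lemma~\ref{vanishing} follows the method of diagonals
of~\cite{gn,in}. The definition of integers by Pell's equation over a
polynomial ring is due to Denef~\cite{de}.

\section{Tangent Lie algebra of a cone}
\label{sect:cone}

In this section we recall the Lie-theoretic description of versal deformations
and locate the tangent cohomology of a cone over a sufficiently ample
embedding.

\subsection{Tangent Lie algebras}

\subsubsection{}
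\label{tangent}
Let $W=\bigoplus_{j\geq0}W_j$ be a finitely generated commutative algebra with
$W_0=k$. Choose a resolution $(P,\delta)\to W$ which is free on homogeneous
generators of positive weights and non-positive degrees, finitely many in each
degree. Let $\fg=\bigoplus_j\fg_j$ be the dg Lie algebra spanned by the
homogeneous derivations of $P$, where $j$ is the weight. Both $\fg$ and
$\Der(P,P)$ map quasi-isomorphically to $\Der(P,W)$. So $\fg$ is a model of the
tangent Lie algebra of~\cite{hi}: it governs the deformations of $W$, and
$$H^i(\fg_j)=T^i(W)_j=\Ext^i_W(\bL_W,W)_j ,$$
where $\bL_W$ is the cotangent complex. The subalgebra $\fg_0$ governs the
deformations of $W$ as a graded algebra.

\subsubsection{Kuranishi maps}
\label{kuranishi}
We need two standard consequences of the theory of minimal $L_\infty$-models,
see~\cite{ma}. Let $\fa$ and $\fh$ be dg Lie algebras whose $H^1$ and $H^2$
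have finite dimension.

First, there is a formal map $\kappa_\fa:H^1(\fa)\to H^2(\fa)$ of the form
$\kappa_\fa(\theta)=\frac12[\theta,\theta]+\ldots$ whose zero scheme is the
base of a miniversal deformation.

Second, a morphism $f:\fh\to\fa$ induces a formal map
$\varphi:H^1(\fh)\to H^1(\fa)$ with linear part $H^1(f)$ such that
\begin{equation}
\label{functorial}
\kappa_\fa\circ\varphi=\Psi\cdot\kappa_\fh,\qquad \Psi(0)=H^2(f),
\end{equation}
where $\Psi$ is a matrix of power series on $H^1(\fh)$.

If the algebras and $f$ are graded by weights, we choose all splittings
homogeneous. Then these maps and the miniversal deformation are
$\mathbb G_m$-equivariant, and an equivariant Maurer--Cartan element has an
equivariant classifying map.

\subsection{Cones}
\label{cones}
Let $Y$ be a connected smooth projective variety of dimension $n\geq3$ with
$H^i(Y,\CO_Y)=0$ for $i>0$. Fix an ample line bundle $H$ and put
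$$L=H^{N},\qquad W=\bigoplus_{j\geq0}H^0(Y,L^j),$$
where $N$ is sufficiently large. Then $W$ is generated by $W_1$ and is
Koszul~\cite{ert}. Since $H^i(Y,L^j)=0$ for $0<i<n$ and all $j$, it is
Cohen--Macaulay of dimension $n+1$. Its canonical module
$\omega=\bigoplus_jH^0(Y,\omega_Y\otimes L^j)$ lives in positive weights.

\subsubsection{}
\begin{thm}{weights}
For sufficiently large $N$ the following holds.

1. If $i\geq1$, then $T^i(W)_0\cong H^i(Y,\CT_Y)$, and $T^i(W)_j=0$ for $j>0$.

2. If $i\leq n+2$, $j<0$ and $T^i(W)_j\neq0$, then $i+j\geq n-1$.
\end{thm}

The proof occupies the rest of the section.

\subsubsection{Duality}
\label{duality}
Let $0\to\CO_Y\to\CE\to\CT_Y\to0$ be the Atiyah extension of $L$. The bundle
$\CE$ does not depend on $N$, and $H^i(\CE)=H^i(\CT_Y)$ for $i>0$. For large
$N$ we have $H^i(\CE\otimes L^j)=0$ if $i>0,\ j>0$, and also if $i<n,\ j<0$.

Let $\fm$ be the ideal of the vertex. Since $W=\mathbf R\mathrm{Hom}_W(\omega,\omega)$,
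graded local duality gives
$$T^i(W)_j=\Ext^i_W(\bL_W\otimes^{\mathbf L}\omega,\omega)_j=
\bigl(H^{n+1-i}_\fm(\bL_W\otimes^{\mathbf L}\omega)_{-j}\bigr)^*.$$
The zeroth homology of $\bL_W\otimes^{\mathbf L}\omega$ is the module
$M=\Omega_W\otimes_W\omega$, whose associated sheaf is
$\CE^\vee\otimes\omega_Y$. The higher homology modules have finite length, as
$\Spec W$ is smooth outside the vertex. Together with Serre duality this gives
$T^i(W)_j=H^i(Y,\CE\otimes L^j)$ for $i<n$, and
$$
T^i(W)_{-j}^*=
\begin{cases}
\Coker\bigl(M_j\to H^0(\CE^\vee\otimes\omega_Y\otimes L^j)\bigr),& i=n,\\
H^0_\fm(M)_j,& i=n+1,\\
H_{i-n-1}(\bL_W\otimes^{\mathbf L}\omega)_j,& i\geq n+2.
\end{cases}
$$
The complex $\bL_W\otimes^{\mathbf L}\omega$ lives in positive weights. Part 1
of the theorem follows, and so does part 2 for $i<n$. It remains to prove that
for $i=n,\,n+1,\,n+2$ the right-hand side vanishes when $j\geq2,\,3,\,4$
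respectively.

\subsubsection{}
\label{koszul}
Let $K_p\subseteq W_1^{\otimes p}=H^0(Y^p,L^{\boxtimes p})$ be the space of
sections vanishing on all diagonals $y_i=y_{i+1}$, $1\leq i<p$. Since $W$ is
Koszul, the Hochschild homology $HH_*(W,\omega)$ is the homology of the complex
$K_*\otimes\omega$ whose differential is the restriction of
$$a_1\cdots a_p\otimes\sigma\ \mapsto\
a_2\cdots a_p\otimes a_1\sigma+(-1)^pa_1\cdots a_{p-1}\otimes a_p\sigma,$$
see~\cite{vdb}, Section 3. This differential is induced by a map of sheaves
$K_p\otimes\CO_Y\to K_{p-1}\otimes L$. For $p=2,3$ let $Z_p$ be the kernel of
that map. Let $Z_1$ be the kernel of the surjection from $W_1\otimes\CO_Y$ to
the bundle $\CE^\vee\otimes L$ of $1$-jets of $L$.

\subsubsection{}
\begin{lem}{vanishing}
For large $N$ one has $H^1(Y,Z_p\otimes\omega_Y\otimes L^j)=0$ for $p=1,2,3$
and all $j\geq1$.
\end{lem}
\begin{proof}
Let $Y^{(p)}$ be the symmetric power. The bundle $H^{\boxtimes p}$ descends to
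an ample bundle $H^{(p)}$ on it; put $L^{(p)}=(H^{(p)})^N$. Let
$\pr:Y\times Y^{(p)}\to Y$ be the projection. We claim that
$$Z_p=\pr_*(\CF_p\otimes L^{(p)})$$
for a coherent sheaf $\CF_p$ on $Y\times Y^{(p)}$ {\em independent of $N$}.

For $p=1$ take the square of the ideal of the diagonal. For $p=2,3$ let
$\varpi:Y\times Y^p\to Y\times Y^{(p)}$ be the quotient map, and let
$\CI\subset\CO_{Y\times Y^p}$ be the ideal of the union of the diagonals used
in~\ref{koszul}. Define $\iota_1,\iota_2:Y\times Y^{p-1}\to Y\times Y^p$ by
$$\iota_1(y_0;\mathbf y)=(y_0;y_0,\mathbf y),\qquad
\iota_2(y_0;\mathbf y)=(y_0;\mathbf y,y_0).$$
As $\varpi\iota_1=\varpi\iota_2$, we have a map of coherent sheaves
$$\iota_1^*+(-1)^p\iota_2^*:\ \varpi_*\CI\to(\varpi\iota_1)_*\CO .$$
Twisting it by $L^{(p)}$ and applying $\pr_*$ gives the map
$K_p\otimes\CO_Y\to W_1^{\otimes(p-1)}\otimes L$ of~\ref{koszul}. Since $\pr_*$
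is left exact, its kernel can be taken as $\CF_p$.

By the Leray spectral sequence, the group in question embeds into
$$H^1\bigl(Y\times Y^{(p)},\ \CF_p\otimes\pr^*\omega_Y\otimes
(H\boxtimes H^{(p)})^N\otimes\pr^*L^{j-1}\bigr).$$
By Fujita's theorem (\cite{la}, 1.4.35), a fixed coherent sheaf twisted by a
large power of an ample bundle and by an arbitrary nef bundle has no higher
cohomology, the bound on the power being independent of the nef bundle. This
proves the lemma.
\end{proof}

\subsubsection{End of the proof of Theorem~\ref{weights}}
By the lemma for $p=1$, the map
$W_1\otimes\omega_{j-1}\to H^0(\CE^\vee\otimes\omega_Y\otimes L^j)$ is onto for
$j\geq2$. It factors through $M_j$. This settles the case $i=n$.

Next, $M=HH_1(W,\omega)$, and $H_1(\bL_W\otimes^{\mathbf L}\omega)$ is a direct
summand of $HH_2(W,\omega)$ by the Hodge decomposition (\cite{lo}, 4.5). This
summand has finite length. So it suffices to show that for $p=1,2$ the module
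$HH_p(W,\omega)$ has no $\fm$-torsion in weights $j\geq p+2$.

The weight $j$ part of $K_*\otimes\omega$ is the complex of global sections of
a complex of sheaves with terms $K_p\otimes\omega_Y\otimes L^{j-p}$. A cycle
whose class is $\fm$-torsion is locally on $Y$ a boundary. The obstruction to
its being a boundary globally lies in
$H^1(Z_{p+1}\otimes\omega_Y\otimes L^{j-p-1})$, which vanishes for $j\geq p+2$.
\qed

\section{Linear sections}
\label{sect:linear}

\subsection{The versal base}

\subsubsection{Assumptions}
\label{assumptions}
Let $Y$ and $W$ be as in Theorem~\ref{weights}. Assume in addition that
$$H^i(Y,\CT_Y)=0\ \text{ for } i\geq3,\qquad r:=\dim H^2(Y,\CT_Y)>0.$$
Fix $0\leq d\leq n$, put $c=n+1-d$, and choose general elements
$h_1,\ldots,h_c\in W_1$. They form a regular sequence, and
$$A=W/(h_1,\ldots,h_c)$$
is a Cohen--Macaulay algebra of dimension $d$, smooth outside the vertex.
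The subscheme $h_2=\ldots=h_c=0$ of $Y$ is smooth of dimension $d$.

Let $O$ be the ring of formal functions on $T^1(A)$, let $O/\fj$ be the base of
the miniversal deformation of $A$, and let $\fd\subseteq O$ be the preimage of
its discriminant ideal.

\subsubsection{}
\begin{thm}{base}
The ring $O$ has a system of coordinates $(v,u,\eta,\zeta)$, where
$u=(u_1,\ldots,u_c)$ and $\eta$ is an $r\times c$ matrix with columns $\eta_j$,
and there is a column $E(v)$ of $r$ power series of order at least two, such
that the following holds.

0. The ring $k[[v]]/(E)$ is a power series ring over the miniversal
deformation ring of $Y$.

1. For $G=E(v)-\sum_ju_j\eta_j$ one has $(G)\subseteq\fj\subseteq(G,\zeta)$.

2. Over $O/(\fj,u)$ the miniversal family has a section through the vertex
whose conormal module is free of rank at least $d+2$.

3. Some power of $u_1$ belongs to $\fd+(u_2,\ldots,u_c)$.
\end{thm}

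We do not determine the whole tangent Lie algebra of $A$. The theorem follows
by comparing it with a subalgebra whose cohomology is easy to calculate.

\subsection{A subalgebra of the tangent Lie algebra}

\subsubsection{}
Let $P$ and $\fg$ be as in~\ref{tangent}. Let $\Lambda$ be the exterior algebra
on generators $\epsilon_1,\ldots,\epsilon_c$ of degree $-1$ and weight $1$, and
write $\partial_j=\partial/\partial\epsilon_j$. Then
$$Q=\Lambda\otimes P,\qquad D=\delta+\sum_jh_j\partial_j$$
is a free resolution of $A$. Let $\fa$ be the span of its homogeneous
derivations. Restriction of derivations to $P$ gives an exact sequence of
complexes
\begin{equation}
\label{restriction}
0\to\bigoplus_jQ\,\partial_j\to\fa\to\Lambda\otimes\fg\to0 .
\end{equation}
The left term has cohomology only in degree one. The right term is the Koszul
complex of $h_1,\ldots,h_c$ acting on the complex $\fg$.

Define $\fh\subseteq\fa$ as the preimage of $\Lambda\otimes\fg_{\geq0}$.
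Equivalently, $\fh$ consists of the derivations which preserve all ideals
$\Lambda\otimes P_{\geq j}$ of $Q$. Since $D$ preserves these ideals, $\fh$ is
a dg Lie subalgebra.

\subsubsection{}
\begin{prop}{subalgebra}
1. The space $H^1(\fh)$ has finite dimension. The classes of
$\partial_1,\ldots,\partial_c$, which have weight $-1$, form a basis of its
part of negative weight.

2. The space $H^2(\fh)$ has weight zero. Restriction to $P$ is a morphism of dg
Lie algebras $\fh_0\to\fg_0$, surjective on $H^1$ and bijective on $H^2$.
In particular, $\dim H^2(\fh)=r$.

3. The map $H^1(\fh)\to T^1(A)$ is bijective in weights $\leq0$, and the map
$H^2(\fh)\to T^2(A)$ is injective.

4. The map $H^1(\fh)_1\to H^2(\fh)^{\oplus c}$ sending $\theta$ to
$([\partial_j,\theta])_j$ is surjective.
\end{prop}
\begin{proof}
Filter the Koszul complexes by the number $l$ of factors $\epsilon_j$. We see
that $H^i(\fa/\fh)_j$ is an iterated extension of subquotients of the spaces
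\begin{equation}
\label{pieces}
\Lambda^l\otimes T^{i+l}(W)_{j-l},\qquad 0\leq l\leq c,
\end{equation}
with $j-l<0$. The same holds for $H^i(\Lambda\otimes\fg_{\geq0})_j$, with
$j-l\geq0$.

1. Each $T^i(W)_{<0}$ has finite dimension, hence so does $H^0(\fa/\fh)$. As
$T^1(A)$ has finite dimension, so does $H^1(\fh)$. The part of negative weight
of the complex $\fh$ itself is spanned by the $\partial_j$.

2. By~(\ref{restriction}), $H^2(\fh)=H^2(\Lambda\otimes\fg_{\geq0})$. By
Theorem~\ref{weights}(1) and the assumptions~\ref{assumptions}, the only
contribution to it comes from $l=j=0$. The weight zero part of
$\Lambda\otimes\fg_{\geq0}$ is $\fg_0$. Thus the elements of $\fh_0$ preserve
$P$, and $\fh_0\to\fg_0$ is a surjective morphism of dg Lie algebras. Its kernel
has cohomology only in degree one.

3. Let $i\leq1$ and $j\leq0$. In~(\ref{pieces}) we then have $i+l\leq n+2$ and
$(i+l)+(j-l)\leq1<n-1$. So $H^i(\fa/\fh)_j=0$ by Theorem~\ref{weights}(2).
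Now use the long exact sequence and part 2.

4. Let $e_1,\ldots,e_c\in\fg_0$ be cocycles of degree two. Since $T^2(W)_1=0$,
there is $b\in\fg_1$ of degree one with $[\delta,b]=\sum h_je_j$. Extend $e_j$
and $b$ to $Q$ by zero on the $\epsilon_i$ and put
$$\theta=\sum_j\epsilon_je_j-b\in\fh .$$
This element has degree one and weight one. The derivation $[D,\theta]$ vanishes
on $P$ by the choice of $b$. Its value on $\epsilon_i$ is $\theta(h_i)$, which
is zero because $Q$ has no elements of positive degree. Thus $\theta$ is a
cocycle, and $[\partial_j,\theta]=e_j$.
\end{proof}

\subsection{Proof of Theorem~\ref{base}}

\subsubsection{The equation}
Choose homogeneous linear coordinates on $T^1(A)$, a coordinate on $T^1(A)_j$
having weight $-j$. By Proposition~\ref{subalgebra} they consist of
coordinates $u_1,\ldots,u_c$ of weight one, which we take dual to the
$\partial_j$, coordinates $v$ of weight zero, and coordinates of negative
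weight.

Choose a homogeneous projection $\pi$ of $T^2(A)$ onto its subspace
$H^2(\fh)\cong k^r$, and put $G=\pi\circ\kappa_\fa$. The components of $G$ lie
in $\fj$ and have weight zero. A monomial of weight zero either involves only
$v$ or is divisible by some $u_j$. Hence
$$G=E(v)-\sum_ju_j\eta_j$$
for some columns $\eta_j$ of power series of weight $-1$.

Apply~\ref{kuranishi} to the inclusion $\fh\subseteq\fa$.
By~(\ref{functorial}), $G\circ\varphi=\pi\Psi\cdot\kappa_\fh$ with
$\pi\Psi(0)=\mathrm{id}$. Therefore $G\circ\varphi$ and $\kappa_\fh$ generate
the same ideal and have the same quadratic part.

The equivariant map $\varphi$ restricts to an isomorphism of the formal
subspaces of weight zero. So $k[[v]]/(E)$ is the miniversal ring of $\fh_0$.
By Proposition~\ref{subalgebra}(2) it is a power series ring over the
miniversal ring of $\fg_0$. Since $H^1(Y,L^j)=0$ for $j\geq0$, graded
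deformations of $W$ are the same as deformations of the pair $(Y,L)$. Since
$H^1(\CO_Y)=H^2(\CO_Y)=0$, the bundle $L$ extends to every deformation of $Y$,
uniquely up to isomorphism. This proves (0).

\subsubsection{The coordinates}
Evaluate the quadratic parts of $G\circ\varphi$ and $\kappa_\fh$ at
$\sum u_j\partial_j+\theta$, where $\theta\in H^1(\fh)_1$. We find that the
linear part of $\eta_j\circ\varphi$ is $\theta\mapsto-[\partial_j,\theta]$.

Let $\rho$ be the formal map with components $(v,u,\eta)$. By parts 3 and 4 of
Proposition~\ref{subalgebra}, $\rho\circ\varphi$ is a submersion. Choose a
section $\sigma'$ of it. Then $\sigma=\varphi\circ\sigma'$ is a section of
$\rho$. In particular, $(v,u,\eta)$ can be completed to a system of coordinates
by functions $\zeta$ which define the image of $\sigma$.

The map $\sigma'$ takes the scheme $E(v)=\sum u_j\eta_j$ into the zero scheme
of $G\circ\varphi$, that is, of $\kappa_\fh$. By~(\ref{functorial}), $\sigma$
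takes it into the zero scheme of $\kappa_\fa$. This means that
$\fj\subseteq(G,\zeta)$, which proves (1).

\subsubsection{The section}
Write $A$ as a quotient of $k[x_1,\ldots,x_e]$ by quadrics, $e=\dim A_1$.
If $e\leq d+1$, then $\dim W_1\leq n+2$, so $W$ is a polynomial ring or a
hypersurface and $T^2(W)=0$. This contradicts $r>0$. Thus $e\geq d+2$.

The miniversal family is equivariant, so it is defined by liftings of the
quadrics which are homogeneous of weight two, the $x_i$ having weight one.
The ring $O/(u)$ has no elements of positive weight. Hence modulo $(u)$ the
lifted equations lie in $(x_1,\ldots,x_e)^2$. So $x=0$ is a section with free
conormal module of rank $e$. This proves (2).

\subsubsection{The discriminant}
The Maurer--Cartan element $u_1\partial_1$ defines the equivariant deformation
$W[u_1]/(h_1+u_1,h_2,\ldots,h_c)$. For reasons of weight, its equivariant
classifying map is the inclusion of the $u_1$-axis in $T^1(A)$. Its fibres
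with $u_1\neq0$ are isomorphic to the smooth variety
$\{h_2=\ldots=h_c=0,\ h_1\neq0\}\subset Y$. The support of a finite module
commutes with base change, so $\fd$ does not vanish on the axis.

The ideal $\fd$ is closed and $\mathbb G_m$-stable. It therefore contains a
homogeneous element of some weight $N$ in which $u_1^N$ occurs with a nonzero
coefficient. In the original linear coordinates, every monomial of weight $N$
not involving $u_2,\ldots,u_c$ is divisible by $u_1^N$. So modulo
$(u_2,\ldots,u_c)$ this element is $u_1^N$ times a unit. This proves (3).
\qed

\section{Smoothings along an arc}
\label{sect:arcs}

In this section we prove Theorem~\ref{universal}. Fix $F_0,\ldots,F_s$ and $d$
as in its statement.

\subsection{Choice of the variety}

\subsubsection{}
\begin{lem}{choice}
There is a variety $Y$ satisfying~\ref{cones} and~\ref{assumptions}, with
$n\geq d$ and $r\geq s+n+1$, whose miniversal deformation ring becomes
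isomorphic to $k[[w]]/(F_0,\ldots,F_s)$ after power series variables are
adjoined to both rings.
\end{lem}
\begin{proof}
By Vakil's theorem (\cite{va}, Theorem 1.1, M1a), every pointed scheme of
finite type over $\bZ$ is connected by smooth morphisms to a point of a
Hilbert scheme of smooth curves in a projective space. Apply this to the prime
ideal $(w)$ of $\bZ[w]/(F_0,\ldots,F_s)$ and pass to $k$-points. We get a
smooth curve $C\subset\bP^N_k$ at which the completed local ring of the Hilbert
scheme is $k[[w]]/(F_0,\ldots,F_s)$, up to power series variables. This ring is
singular, so $N\geq3$.

Let $f:Y_1\to\bP^N$ be the blowing up of $C$. Then
$\mathbf Rf_*\CT_{Y_1}=\Ker(\CT_{\bP^N}\to N_C)$ is the sheaf of vector fields
tangent to $C$. Hence $H^i(\CT_{Y_1})=H^{i-1}(C,N_C)$ for $i\geq2$, which
vanishes for $i\geq3$. Moreover, the deformations of $Y_1$ are those of the pair
$(\bP^N,C)$. As $\bP^N$ is rigid, the local Hilbert functor of $C$ is smooth
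over the deformation functor of $Y_1$.

Let $Y_2$ be the blowing up of $\bP^3$ along a smooth plane curve $C'$. The
same remarks apply to it. The Hilbert scheme is smooth at the complete
intersection $C'$, so $Y_2$ is unobstructed. On the other hand,
$H^2(\CT_{Y_2})$ contains $H^1(C',\CO(1))$, whose dimension tends to infinity
with the degree of $C'$.

Put $Y=Y_1\times Y_2\times\bP^d$. The structure sheaves of the factors have no
higher cohomology. So $H^*(\CT_Y)$ is the sum of the corresponding spaces for
the factors, and the miniversal base of $Y$ is the product of their bases.
The dimension $n$ does not depend on $C'$, so it remains to take $C'$ of large
degree.
\end{proof}

\subsubsection{}
\label{normalform}
Apply Theorem~\ref{base} to this $Y$. Let $F(w)$ be the column
$(F_0,\ldots,F_s,0,\ldots,0)$ of length $r$; we number rows from $0$ to $r-1$.
By Theorem~\ref{base}(0) there is an isomorphism
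$$k[[v,v']]/(E)\cong k[[w,w']]/(F)$$
for some extra variables $v',w'$. Both ideals lie in the square of the maximal
ideal, so it lifts to an isomorphism $k[[v,v']]\cong k[[w,w']]$. Over a local
ring, two systems of $r$ generators of one ideal differ by an invertible
matrix. Thus $F=gE$ with $g\in GL_r(k[[w,w']])$.

Replace $O$ by $O[[v']]$, extending the family trivially. Replace $\eta$ by
$g\eta$, and include $w'$ among the coordinates $\zeta$. We obtain a versal
deformation of $A$ and coordinates $(w,u,\eta,\zeta)$ for which parts 1--3 of
Theorem~\ref{base} hold with
\begin{equation}
\label{G}
G=F(w)-\sum_{j=1}^cu_j\eta_j .
\end{equation}
From now on $G$ denotes this column of polynomials on the affine space
$\bA^M$ with coordinates $(w,u,\eta,\zeta)$.

\subsection{Algebraization}
We have to move to a point with $\eta\neq0$, and for this we need an algebraic
family. Three classical results will be used.

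\begin{itemize}
\item The formal miniversal deformation of an equidimensional isolated
singularity is induced by a flat morphism of schemes of finite type over $k$
(Elkik~\cite{el}, Section IV).
\item For a flat affine family of finite type whose non-smooth locus is finite
over the base, versality is an open condition on the base (\cite{ar2},
Section 4; \cite{fl}).
\item Consider a finite system of polynomial equations over a local ring of a
$k$-scheme of finite type. Any solution in the completion can be approximated
to any order by a solution in the henselization (Artin~\cite{ar1}).
\end{itemize}

\subsubsection{}
\begin{prop}{algebraic}
There exist an affine scheme $U$, an \'etale map $\chi:U\to\bA^M$ whose image
contains the origin, a closed subscheme $V\subseteq U$, and a flat affine
family $\CX\to V$ of finite type with Cohen--Macaulay fibres of pure dimension
$d$, such that $\Sing(\CX/V)$ is finite over $V$ and the following holds.

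1. $\chi^{-1}\{G=0,\ \zeta=0\}\subseteq V\subseteq\chi^{-1}\{G=0\}$ as schemes.

2. Over $V\cap\{u=0\}$ the family has a section $\beta$ such that all fibres of
the sheaf $\beta^*\Omega_{\CX/V}$ have dimension at least $d+2$.

3. The fibres of $\CX$ over the points with $u_1\neq0$, $u_2=\ldots=u_c=0$ are
smooth.

4. The family is versal at each closed point of $V$.
\end{prop}
\begin{proof}
By Elkik's theorem the formal family of~\ref{normalform}, completed at the
vertex, comes from a flat affine family $\CX\to V$ of finite type and a point
$0\in V$. Shrink $\CX$ so that its fibres are Cohen--Macaulay of pure dimension
$d$. The scheme $\Sing(\CX/V)$ is quasi-finite over $V$ at the vertex. After an
\'etale base change and a further shrinking of $\CX$, it becomes finite over
$V$, with the vertex as its only point over $0$. Its discriminant ideal then
induces the formal one. Near $0$, embed $V$ into a smooth affine scheme $U$
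with $\widehat\CO_{U,0}\cong O$, compatibly with $\widehat\CO_{V,0}\cong O/\fj$.

Now regard as unknowns the functions $w,u,\eta,\zeta$ and the coordinates of
the section of Theorem~\ref{base}(2) in some embedding of $\CX$ into an affine
space over $U$. These unknowns satisfy the following conditions:
\begin{itemize}
\item $(G)\subseteq\fj\subseteq(G,\zeta)$;
\item the equations of $\CX$ and the generators of the $(d+1)$-st Fitting ideal
of $\Omega_{\CX/V}$, evaluated on the section, belong to $\fj+(u)$;
\item $u_1^N\in\fd+(u_2,\ldots,u_c)$ for a certain $N$.
\end{itemize}
The ideals $\fj$ and $\fd$ are generated by regular functions on $U$, and $G$ is
polynomial. So, once the coefficients expressing these memberships are added
to the unknowns, the conditions form a finite system of polynomial equations
over $\CO_{U,0}$. Approximate the formal solution modulo the square of the
maximal ideal. The new functions $w,u,\eta,\zeta$ define a map $\chi$ which is
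\'etale at $0$ and sends $0$ to the origin. Properties 1--3 hold on a suitable
affine \'etale neighbourhood of $0$. Property 4 holds after shrinking it, by
openness of versality.
\end{proof}

\subsection{Proof of Theorem~\ref{universal}}

\subsubsection{The singularities}
\label{construction}
Recall that $r\geq s+c$. For $\lambda\in k$ let $\eta^\lambda$ be the
$r\times c$ matrix whose rows $0,s+1,\ldots,s+c-1$ form $\lambda$ times the
identity matrix and whose other rows are zero. The image of $\chi$ is open and
contains the origin. So there are $\lambda\neq0$ and a closed point $b\in U$
with
$$\chi(b)=(0,0,\eta^\lambda,0).$$
By Proposition~\ref{algebraic}(1), $b\in V$. Define $X_0$ as the singularity
$(\CX_b,\beta(b))$. The spaces $T^1$ and $T^2$ of the affine scheme $\CX_b$ are
the sums of those of its singular points. Hence $\CX$ induces a versal
deformation of $X_0$.

Let $\gamma$ be an arc with $F(\gamma)=0$. The arc
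$(\gamma(y),0,\eta^\lambda,0)$ in $\bA^M$ has a unique lifting $\widetilde\gamma$
to $U$ starting at $b$, and this lifting lies in $V\cap\{u=0\}$. Define
$X_\gamma$ as the completion of $\widetilde\gamma^*\CX$ at $\beta(b)$.

The scheme $X_\gamma$ is Cohen--Macaulay of dimension $d+1$. Its singular locus
is finite over $k[[y]]$, and it contains the section $\beta$ by
Proposition~\ref{algebraic}(2). So it has dimension one.

Put $R=k[[y,t]]$.

\subsubsection{A solution gives a smoothing}
\label{sufficiency}
Let $w$ satisfy~(\ref{criterion}). Put
$$u_1=F_0(w)/\lambda,\qquad u_2=\ldots=u_c=0,\qquad\zeta=0.$$
Let $\eta$ be obtained from $\eta^\lambda$ by placing $F_i(w)/u_1\in tR$ in row
$i$ of the first column, for $1\leq i\leq s$. Then $G=0$. Lifting along $\chi$
we get a map $\Spec R\to V$ which extends $\widetilde\gamma$.

Since $u_1$ is invertible in $R[t^{-1}]$, the induced family is smooth over
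$R[t^{-1}]$ by Proposition~\ref{algebraic}(3). So its total space is regular
outside $t=0$. By excellence, the same is true for its completion at
$\beta(b)$. This completion is a smoothing of $X_\gamma$.

\subsubsection{A smoothing gives a solution}
Let $B$ be a smoothing of $X_\gamma$. Lift $y$ to $B$. The sequence $t,y$ is
regular in $B$, so $B$ is flat over $R$. Thus $B$ is a deformation of $X_0$
over $R$ which restricts to $X_\gamma$ over $R/tR$. By versality it is induced
by a map $\Spec R\to V$ extending $\widetilde\gamma$. Composing with $\chi$, we
get elements $w,u,\eta$ over $R$ such that
$$F(w)=\sum_ju_j\eta_j,\qquad
(w,u,\eta)\equiv(\gamma,0,\eta^\lambda)\pmod t .$$

The rows $0,s+1,\ldots,s+c-1$ of $\eta$ form an invertible matrix, which takes
$u$ to $(F_0(w),0,\ldots,0)$. Therefore $(u_1,\ldots,u_c)R=F_0(w)R$. The rows
$1,\ldots,s$ of $\eta$ are divisible by $t$. Therefore $F_i(w)\in tF_0(w)R$ for
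$1\leq i\leq s$. It remains to show that $F_0(w)$ is a unit times a power of
$t$.

Suppose it is not. Since $R$ is factorial, there is a prime ideal $\fp$ of $R$
which contains $F_0(w)$, hence all $u_j$, but does not contain $t$. The section
$\beta$ gives a surjection of $R$-algebras $B\to R/\fp$. Let $\fq$ be its
kernel. Then $t\notin\fq$, so $B_\fq$ is regular, and its dimension is at most
$\dim B-1=d+1$. On the other hand, the cotangent space of $B_\fq/\fp B_\fq$ is
the fibre of $\beta^*\Omega_{\CX/V}$ at $\fp$, and has dimension at least $d+2$.
This contradiction proves Theorem~\ref{universal}.
\qed

\section{Examples}
\label{sect:examples}

We now choose the polynomials $F_i$ and the arcs which yield
Theorem~\ref{main}.

\subsection{The equations}
Let $S\subseteq\bZ$ be recursively enumerable. By the theorem of Davis, Putnam,
Robinson and Matiyasevich~\cite{mat}, there is a polynomial $\Phi$ with integer
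coefficients such that
$$S=\{n_0\in\bZ\mid \Phi(n_0,n_1,\ldots,n_l)=0
\text{ for some } n_1,\ldots,n_l\in\bZ\}.$$

\subsubsection{}
\begin{lem}{pell}{\em (Denef~\cite{de}.)}
If $p,q\in k[z]$ satisfy $p^2-(z^2-1)q^2=1$, then $q(1)\in\bZ$. Every integer
occurs in this way.
\end{lem}
\begin{proof}
Put $z=(\vartheta+\vartheta^{-1})/2$. The element
$p+q\,(\vartheta-\vartheta^{-1})/2$ of $k[\vartheta,\vartheta^{-1}]$ has norm
one over $k[z]$ if and only if it equals $\pm\vartheta^n$ for some $n\in\bZ$.
In that case $q=\pm(\vartheta^n-\vartheta^{-n})/(\vartheta-\vartheta^{-1})$ and
$q(1)=\pm n$.
\end{proof}

\subsubsection{}
Take as variables
$$w=(\xi,\alpha,\tau,\nu,\ \tilde p_0,\ldots,\tilde p_l,\
\tilde q_0,\ldots,\tilde q_l,\ \tilde f,\tilde g).$$
Write $z=\xi/\tau$, $p_i=\tilde p_i/\nu$, $q_i=\tilde q_i/\nu$,
$f=\tilde f/\nu$ and $g=\tilde g/\nu$. Let $E_1,\ldots,E_s$, where $s=l+3$, be
the following elements of $\bZ[w][(\tau\nu)^{-1}]$:
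\begin{gather}
p_i^2-(z^2-1)q_i^2-1\qquad(0\leq i\leq l),\label{e1}\\
\Phi(q_0,\ldots,q_l)-(z-1)f,\label{e2}\\
\alpha/\tau-(z-1)q_0-(z-1)^2g.\label{e3}
\end{gather}
Choose $e\geq1$ so that all $(\tau\nu)^{e-1}E_i$ are polynomials, and put
$$F_0=(\tau\nu)^{e+1},\qquad F_i=(\tau\nu)^eE_i\quad(1\leq i\leq s).$$
All these polynomials are divisible by $\tau\nu$. So they have order at least
two, and they vanish on the arcs
$$\gamma_a(y)=(y,ay,0,\ldots,0),\qquad a\in k.$$

\subsubsection{}
\begin{prop}{diophantine}
1. If $a\in S$, there is $w\in k[y,t]^m$ with $w(y,0)=\gamma_a(y)$ such that
$F_0(w)$ is a power of $t$ and $F_1(w)=\ldots=F_s(w)=0$.

2. If the system~(\ref{criterion}) has a solution for $\gamma=\gamma_a$, then
$a\in S$.
\end{prop}
\begin{proof}
1. Let $\Phi(n_0,\ldots,n_l)=0$ with $n_0=a$. By Lemma~\ref{pell} there are
$p_i,q_i\in k[z]$ for which~(\ref{e1}) vanishes and $q_i(1)=n_i$. Then
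$$f=\Phi(q_0,\ldots,q_l)/(z-1),\qquad g=(a-q_0)/(z-1)$$
are polynomials. Let $N'$ be a positive integer greater than the degrees of
$p_i,q_i,f,g$. Put
$$\xi=y,\quad\alpha=a(y-t),\quad\tau=t,\quad\nu=t^{N'},\quad
\tilde p_i=t^{N'}p_i(y/t),$$
and define $\tilde q_i,\tilde f,\tilde g$ in the same way as $\tilde p_i$. This
$w$ has the required properties.

2. Let $w$ be a solution in $R=k[[y,t]]$. Since $R$ is factorial, each of
$\tau$ and $\nu$ is a unit times a positive power of $t$. Units of $R$ have
roots of all orders. So, multiplying $t$ by a unit, we may assume that
$\tau=t^\mu$ with $\mu\geq1$. We have $R=k[[\xi,t]]$ and
$\alpha=a\xi+t\,\alpha'(\xi,t)$ for some $\alpha'\in R$. The condition
$F_i(w)\in F_0(w)R$ implies $E_i(w)\in tR$.

The substitution $\xi\mapsto t^\mu z$ defines a homomorphism
$$R[t^{-1}]\to k[z]((t))$$
which takes $R$ into $k[z][[t]]$ and $\xi/\tau$ to the variable $z$. Denote the
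images of $p_i,q_i,f,g$ by the same letters. The
expressions~(\ref{e1})--(\ref{e3}) now lie in $t\,k[z][[t]]$.

We claim that $p_i$ and $q_i$ contain no negative powers of $t$. Otherwise let
$\bar p,\bar q\in k[z]$ be their coefficients at the lowest power of $t$ which
occurs in either of them. Then~(\ref{e1}) gives $\bar p^2=(z^2-1)\bar q^2$,
which is impossible as $z^2-1$ is not a square in $k(z)$. So we can
reduce~(\ref{e1}) modulo $t$. By Lemma~\ref{pell}, the value $n_i$ of $q_i$ at
$z=1$, $t=0$ is an integer. Setting $z=1$ in~(\ref{e2}), we get
$\Phi(n_0,\ldots,n_l)=0$.

Finally, the image of $\alpha/\tau$ is congruent to
$az+t^{1-\mu}\alpha'(0,t)$ modulo $t\,k[z][[t]]$. Differentiate~(\ref{e3}) with
respect to $z$ and set $z=1$. This gives $a=n_0$. Hence $a\in S$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Apply the construction of Section~\ref{sect:arcs} to these polynomials. Let
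$T$ be the fibre product of $\chi:U\to\bA^M$ with the map
$$\bA^2\to\bA^M,\qquad(a,y)\mapsto(\gamma_a(y),0,\eta^\lambda,0).$$
The scheme $T$ is affine and \'etale over $\bA^2$. It maps to $V$ by
Proposition~\ref{algebraic}(1). Put $\CY=\CX\times_VT$, and map it to $\bA^1$
by the coordinate $a$. This map is flat. The points $(a,0,b)$ of $T$, together
with the point $\beta(b)$ of $\CX$, define a section $x$.

The completion of $\CY_a$ at $x(a)$ is $X_{\gamma_a}$. So part 1 of the theorem
follows from~\ref{construction}. Part 3 follows from Theorem~\ref{universal}
and Proposition~\ref{diophantine}(2).

Let $a\in S$, and let $w(y,t)$ be the polynomial solution of
Proposition~\ref{diophantine}(1). Let $T'$ be the fibre product of $\chi$ with
the map
$$\bA^2\to\bA^M,\qquad
(y,t)\mapsto\bigl(w,\ (F_0(w)/\lambda,0,\ldots,0),\ \eta^\lambda,\ 0\bigr).$$
This map lands in $\{G=0,\ \zeta=0\}$, so $T'$ maps to $V$. The affine scheme
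$\CX\times_VT'$ is flat over the $t$-line, and its fibre at $t=0$ is $\CY_a$.
Since $F_0(w)$ is a power of $t$, the other fibres are smooth by
Proposition~\ref{algebraic}(3). This proves part 2.
\qed

\appendix
\section{Isolated singularities}
\label{app}

The following consequence of Elkik's theorem is used only to show that the
dimensions in Corollary~\ref{undecidable} are optimal.

\subsection{}
\begin{prop}{isolated}
There is an algorithm which decides whether an isolated Cohen--Macaulay
singularity $(X,x)$ over $\overline\bQ$ is smoothable.
\end{prop}
\begin{proof}
We may assume that $x$ is a singular point; let $d$ be the dimension of $X$ at
$x$. Call a {\em certificate} a morphism $(\CX,x')\to(V,0)$ of pointed affine
schemes of finite type, together with a common \'etale neighbourhood of
$(\CX_0,x')$ and $(X,x)$, such that
\begin{itemize}
\item the morphism is flat at $x'$;
\item the scheme $Z$ defined by the $d$-th Fitting ideal of $\Omega_{\CX/V}$ is
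finite over $V$, and $x'$ is its only point over $0$;
\item the resulting deformation of $(X,x)$ is versal.
\end{itemize}
A certificate exists by Elkik's theorem, as in the proof of
Proposition~\ref{algebraic}.

Each condition can be confirmed by a finite calculation. Flatness at $x'$ is
witnessed by a lifting of the relations among the equations of the fibre.
\'Etaleness and the condition on $Z$ are checked with Gr\"obner bases. For
versality, write $\CO_{V,0}=O/\fj$ with $(O,\fm)$ regular and
$\fj\subseteq\fm^2$. The deformation is versal if and only if the
Kodaira--Spencer map to $T^1$ is surjective and the map
$(\fj/\fm\fj)^*\to T^2$, given by the obstruction to extending the family over
$O/\fm\fj$, is injective. Both maps can be computed over the artinian ring
$O/(\fm\fj+\fm^l)$, where $l\geq2$ is such that $\fj\cap\fm^l\subseteq\fm\fj$.
Thus an exhaustive search finds a certificate.

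By versality, every deformation of $(X,x)$ over $k[[t]]$ is induced by an arc
in $(V,0)$. It is a smoothing if and only if the generic point of the arc lies
outside the closed image of $Z$. Such an arc exists if and only if this image
is not a neighbourhood of $0$ in $V$, and that is decidable.
\end{proof}

\begin{thebibliography}{ERT}

\bibitem[A1]{ar1} M.~Artin, Algebraic approximation of structures over complete
local rings, Publ. Math. IHES {\bf 36} (1969), 23--58.

\bibitem[A2]{ar2} M.~Artin, Versal deformations and algebraic stacks, Invent.
Math. {\bf 27} (1974), 165--189.

\bibitem[BC]{bc} K.~Behnke, J.~A.~Christophersen, Hypersurface sections and
obstructions (rational surface singularities), Compositio Math. {\bf 77} (1991).

\bibitem[D]{de} J.~Denef, The Diophantine problem for polynomial rings and
fields of rational functions, Trans. Amer. Math. Soc. {\bf 242} (1978), 391--399.

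\bibitem[ERT]{ert} D.~Eisenbud, A.~Reeves, B.~Totaro, Initial ideals, Veronese
subrings, and rates of algebras, Adv. Math. {\bf 109} (1994), 168--187.

\bibitem[E]{el} R.~Elkik, Solutions d'\'equations \`a coefficients dans un anneau
hens\'elien, Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 6} (1973), 553--603.

\bibitem[F]{fl} H.~Flenner, Ein Kriterium f\"ur die Offenheit der Versalit\"at,
Math. Z. {\bf 178} (1981), 449--473.

\bibitem[Gn]{gn} M.~Green, Koszul cohomology and the geometry of projective
varieties II, J. Differential Geom. {\bf 20} (1984), 279--289.

\bibitem[Gr]{gr} G.-M.~Greuel, Deformation and smoothing of singularities,
arXiv:1903.03661.

\bibitem[H]{hi} V.~Hinich, Deformations of sheaves of algebras, Adv. Math.
{\bf 195} (2005), 102--164.

\bibitem[I]{in} S.~P.~Inamdar, On syzygies of projective varieties, Pacific J.
Math. {\bf 177} (1997), 71--76.

\bibitem[J]{je} J.~Jelisiejew, Pathologies on the Hilbert scheme of points,
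Invent. Math. {\bf 220} (2020), 581--610.

\bibitem[JS]{js} T.~de Jong, D.~van Straten, A deformation theory for
non-isolated singularities, Abh. Math. Sem. Univ. Hamburg {\bf 60} (1990),
177--208.

\bibitem[La]{la} R.~Lazarsfeld, Positivity in algebraic geometry I, Springer, 2004.

\bibitem[Lo]{lo} J.-L.~Loday, Cyclic homology, 2nd ed., Springer, 1998.

\bibitem[Man]{ma} M.~Manetti, Lie methods in deformation theory, Springer, 2022.

\bibitem[Mat]{mat} Yu.~Matiyasevich, Hilbert's tenth problem, MIT Press, 1993.

\bibitem[Pi]{pi} H.~Pinkham, Deformations of algebraic varieties with $G_m$
action, Ast\'erisque {\bf 20} (1974).

\bibitem[Po]{po} B.~Poonen, Undecidable problems: a sampler, arXiv:1204.0299.

\bibitem[Sch]{sch} M.~Schlessinger, On rigid singularities, Rice Univ. Studies
{\bf 59} (1973), 147--162.

\bibitem[Sm]{sc} Smoothing components of normal surface singularities and
Koll\'ar's conjecture, preprint, arXiv:2612.16025.

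\bibitem[St]{st} J.~Stevens, Non-smoothable curve singularities, arXiv:2504.00854.

\bibitem[T]{tz} N.~Tziolas, Smoothings of schemes with non-isolated
singularities, arXiv:0808.0436.

\bibitem[Va]{va} R.~Vakil, Murphy's law in algebraic geometry: badly-behaved
deformation spaces, Invent. Math. {\bf 164} (2006), 569--590.

\bibitem[VdB]{vdb} M.~Van den Bergh, Noncommutative homology of some
three-dimensional quantum spaces, $K$-Theory {\bf 8} (1994), 213--230.

\end{thebibliography}

\end{document}
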